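\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}
\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cF{\mathcal F}\def\X{\mathbb X}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\textbf{Non-ergodicity of One-Dimensional Attractive Spin}}
\smallskip
\centerline{\Large\textbf{Systems with Positive Inhomogeneous Rates}}
\bigskip

{\narrower\narrower
\centerline{\textbf{Abstract}}
We construct an attractive finite range spin system on $\Z$ whose flip rates are bounded away from zero and infinity and which has more than one invariant measure. The rates do not depend on time. They depend on the site through a uniformly recurrent sequence over a finite set of rules, and the two phases survive every small perturbation of the rates. Thus the positive rates conjecture for attractive systems is false without translation invariance. The translation invariant case is not decided here. The proof uses a hierarchy of simulations in which many signals share a few wires by random access, so that no schedule is needed.
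\par}

\section{Introduction}

\subsection{Background}

A {\it spin system} on $\Z$ is a continuous-time Markov process $(\eta_t)_{t\ge0}$ on $\{0,1\}^\Z$ in which the spin at $x$ flips at rate $c(x,\eta)$. It has {\it range} $r$ if $c(x,\eta)$ depends only on the spins in $[x-r,x+r]$. It has {\it positive rates} if
\[
0<\inf_{x,\eta}c(x,\eta)\le\sup_{x,\eta}c(x,\eta)<\infty .
\]
It is {\it attractive} if the rate of each flip $0\to1$ increases with $\eta$ and the rate of each flip $1\to0$ decreases with $\eta$. It is {\it ergodic} if its law converges to the same limit from every initial state. The standard reference is \cite{Lig}.

A bounded finite range interaction on $\Z$ has a single Gibbs measure, whether or not it is homogeneous. The {\it positive rates conjecture} was the corresponding prediction for dynamics: a translation invariant finite range system on $\Z$ with positive rates should be ergodic. Gray \cite{Gr82} proved this for attractive nearest neighbour spin systems. For attractive systems of longer range we know of no general theorem. Related results in discrete time can be found in \cite{GT,MST}. In two dimensions the picture is different, since Toom's monotone rule keeps two phases under all sufficiently small noise \cite{Toom}.

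The known one-dimensional counterexamples are hierarchical error-correcting schemes. Tsirelson \cite{Tsi} built one from majority votes, with rules that vary with the site and also with the discrete time. Developing ideas of Kurdyumov \cite{Kur}, G\'acs constructed homogeneous counterexamples, first in discrete time \cite{Ga86} and then in continuous time \cite{Ga01}; see \cite{Gr01} for an exposition. All these schemes follow a schedule, which tells the signals when to use the narrow channel that a line provides. In \cite{Tsi} the schedule is imposed from outside. In \cite{Ga86,Ga01} the cells compute it with counters, and the dynamics is not attractive.

An attractive spin system with time-independent rates is badly suited to following a schedule. Started from all ones, its law decreases monotonically in time. Moreover, by Harris' inequality \cite{Har}, its spins are positively correlated at each time whenever the initial state is deterministic. So two signals cannot be made to avoid each other. As far as we know, it has been open whether an attractive finite range spin system on $\Z$ with positive rates can be non-ergodic at all, even when the rates may vary from site to site. We show that it can.

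\subsection{Main result}

A {\it rule} of range $r$ is a function $\rho:\{0,1\}^{\{-r,\dots,r\}}\to[0,\infty)$. Given a finite set $\cR$ of rules, each $\omega\in\cR^\Z$ defines a spin system with rates
\[
c^\omega(x,\eta)=\omega_x\big(\eta(x-r),\dots,\eta(x+r)\big).
\]
A rule is called attractive if these rates have the monotonicity described above. For $b\in\{0,1\}$, let $\P_b$ denote the law of a system started with all spins equal to $b$.

\begin{thm}\label{main}
Let $0<\delta<1/2$. There are a finite set $\cR$ of attractive, strictly positive rules of finite range, a nonempty closed shift invariant set $\X\subset\cR^\Z$, and $\varepsilon>0$ with the following property. For every $\omega\in\X$ there is a periodic set $Z\subset\Z$ of density at least $1-\delta$ such that every finite range spin system with $\sup_{x,\eta}|c(x,\eta)-c^\omega(x,\eta)|\le\varepsilon$ satisfies
\begin{equation}\label{memory}
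\P_b\big(\eta_t(x)=b\big)\ge1-\delta,\qquad x\in Z,\ b\in\{0,1\},
\end{equation}
for all $t\ge0$. In particular, each of these systems has at least two invariant measures.
\end{thm}

The construction has two further consequences. Adding an {\it external field} $(h_x)_{x\in\Z}$ to a spin system means adding $h_x^+$ to the rate of $0\to1$ at $x$, and $h_x^-$ to the rate of $1\to0$.

\begin{thm}\label{second}
{\rm(i)} There are a translation invariant, attractive, finite range spin system on $\Z$ with positive rates, and an external field with three values $-H,0,H$, such that the system in this field has at least two invariant measures.

{\rm(ii)} The set $\cR$ in Theorem \ref{main} can be chosen so that, for arbitrarily large $L$, some $L$-periodic $\omega\in\cR^\Z$ gives a system that satisfies \eqref{memory} for all $t\le\exp(L^{1/11})$, with a periodic set $Z$ of density at least $1-\delta$.
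\end{thm}

Three comments are in order.

\begin{itemize}
\item[(1)] A nonempty closed shift invariant set contains a uniformly recurrent point and carries an ergodic invariant measure. Hence the rules in Theorem \ref{main} may be taken uniformly recurrent, or as a stationary ergodic random environment. The admissible perturbations include a small constant field of either sign. So, as in Toom's model, coexistence requires no symmetry and no tuning.

\item[(2)] We do not settle the conjecture for translation invariant attractive systems, because our rules store the layout of the hierarchy. We also do not treat inhomogeneous nearest neighbour systems, since our range is large. Theorem \ref{second} does limit the possible proofs of the conjecture. Such a proof cannot tolerate a general bounded field, and for periodic systems it cannot give a rate of convergence that depends only on the range and the bounds on the rates.

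\item[(3)] The infinite hierarchy of increasingly reliable levels is taken from \cite{Tsi,Kur,Ga86,Ga01}, and restoration by redundancy goes back to von Neumann \cite{vN}. The new part is a simulation step that is monotone and has no schedule. Each stored copy of a bit asks for an update at its own rare random times, by sending an address along shared wires. Simultaneous requests are not prevented. They spoil only the few copies that are asking at that moment, and these are outvoted. The ingredients are familiar in engineering: random access \cite{Abr}, superimposed codes \cite{KS}, and Muller's majority gate with feedback \cite{MB}.
\end{itemize}

Section 2 introduces networks of monotone gates and builds a narrower network that simulates a given one. Section 3 proves a general reliability theorem for towers of such simulations and derives Theorems \ref{main} and \ref{second} from it.

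\section{Networks and their simulation}

We first define networks and fix the scales. The simulating network is constructed afterwards.

\subsection{Networks and the associated spin systems}\label{sec:net}

A {\it network of width $k$} has the set of sites $\Z\times\{1,\dots,k\}$. The sites with first coordinate $i$ form {\it cell} $i$. Each site is a {\it gate}, a {\it $1$-source} or a {\it $0$-source}, and the first site $(i,1)$ of each cell is a gate. A gate $v$ has at most three inputs, which lie in its own cell or in the adjacent cells and may include $v$. It also has an increasing Boolean function $F_v$ of these inputs, which may be constant. The networks of a given width form a compact space in the product topology.

Fix a large integer $k_0$ and put
\[
p_{k_0}=4^{-k_0^3},\qquad \gamma_{k_0}=1/20,\qquad \tau_{k_0}=1/p_{k_0},\qquad T_{k_0}=k_0^{26}\tau_{k_0}.
\]
For $k\ge k_0$, define $\theta_k=k^{22}\tau_k$ and
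\begin{equation}\label{scales}
p_{k+1}=p_k^{k^2},\quad \gamma_{k+1}=\gamma_k+\frac5{k^2},\quad
\tau_{k+1}=p_k^{-3/2}T_k,\quad T_{k+1}=p_k^{-4}T_k .
\end{equation}
Then $p_k^{-1/2}$ is an even integer and $p_k\le4^{-k^3}$. If $k_0$ exceeds an absolute constant, then for all $k\ge k_0$,
\begin{equation}\label{slack}
\gamma_k\le\frac1{10},\quad 2\theta_k<T_k,\quad k^{100}2^{k^2}\le p_k^{-1/20},\quad \exp(-p_k^{-1/4})\le p_k^{k^5}.
\end{equation}
The numerical inequalities below use only \eqref{slack} and the largeness of $k_0$.

A network of width $k_0$ is given the following dynamics, driven by independent Poisson {\it marks}.
\begin{itemize}
\item A gate $v$ has marks at rate $1$. At each mark it takes the current value of $F_v$.
\item A $b$-source has marks at rate $p_{k_0}/\theta_{k_0}$ that set it to $b$, and marks at rate $1/\theta_{k_0}$ that set it to $1-b$.
\end{itemize}
Thus a $b$-source emits rare pulses of value $b$. Identifying $(i,j)$ with $ik_0+j\in\Z$, we obtain a spin system of range at most $2k_0$, whose rates we denote by $c^0$. It is attractive because each $F_v$ is increasing. The {\it type} of a site consists of its kind and, for a gate, its function and the relative positions of its inputs. There are finitely many types.

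\subsection{The simulating network}\label{sec:sim}

Let $k\ge k_0$, and let $\cN'$ be a network of width $k+1$. By using $v$ itself as a dummy input, we may assume that each gate $v$ of $\cN'$ has exactly three inputs $v^1,v^2,v^3$. We construct a network $\cN=\Phi_k(\cN')$ of width $k$. Put
\[
m=k^2,\qquad a=k^5,\qquad Q=Q_k=5(k+1)a^4,\qquad \ell=\lceil\log_2(k+1)\rceil .
\]
The cells $IQ,\dots,(I+1)Q-1$ of $\cN$ form {\it block} $I$, which will simulate cell $I$ of $\cN'$. The block is cut into $k+1$ {\it segments} of $5a^4$ cells, one for each site of that cell. Every fifth cell of $\cN$ is a {\it station}. A station $\sigma$ contains a $1$-source $\pi_\sigma$ and a $0$-source $\bar\pi_\sigma$, and there are no other sources.

A {\it latch} is a gate $\lambda$ with function
\[
F_\lambda=\operatorname{Maj}(\alpha,\lambda,\beta),
\]
where $\alpha$ and $\beta$ are two further gates in its cell. Latches and sources are called {\it terminals}. For each site $v$ of $\cN'$ we specify the latches in its segment and an increasing function $d_v$ of them. We also specify the functions $\hat\alpha,\hat\beta$ of the terminals that their gates $\alpha,\beta$ are to compute.

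\medskip
\noindent(i) {\it Sources.}
If $v$ is a source, its segment has one latch $\lambda$, and $d_v=\lambda$. Fix disjoint sets $\Sigma,\Sigma'$ of stations in the segment, with $|\Sigma|=m$ and $|\Sigma'|=3$. If $v$ is a $1$-source, let
\begin{equation}\label{sourcelatch}
\hat\alpha=\bigwedge_{\sigma\in\Sigma}\pi_\sigma,\qquad
\hat\beta=\bigvee_{\sigma\in\Sigma'}\bar\pi_\sigma .
\end{equation}
If $v$ is a $0$-source, interchange $\Sigma$ and $\Sigma'$.

\medskip
\noindent(ii) {\it Gates.}
If $v$ is a gate, each of the $a^4$ stations $\sigma$ of its segment has a latch $\lambda_\sigma$. Divide these stations into $a^2$ groups of $a^2$ consecutive ones, and put
\[
d_v=\bigwedge_{\text{groups }G}\ \bigvee_{\sigma\in G}\lambda_\sigma .
\]
For either value of $b$,
\begin{equation}\label{decode}
d_v=b\quad\text{if fewer than $a^2$ of these latches differ from $b$.}
\end{equation}

Give the sites $v$ of cell $I$ distinct {\it addresses} $W_v\subset\{1,\dots,2\ell\}$, each of size $\ell$. In the following formulas $v$ runs over the gates of cell $I$, the notation $\sigma\in v$ means that $\sigma$ is a station in the segment of $v$, and $1\le\mu\le2\ell$, $1\le\nu\le3$:
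\begin{align*}
e_{I,\mu}&=\bigvee_{v:\,\mu\in W_v}\ \bigvee_{\sigma\in v}\pi_\sigma, &
q_{I,\nu}&=\bigvee_v\Big(d_{v^\nu}\wedge\bigwedge_{\mu\in W_v}e_{I,\mu}\Big),\\
\bar e_{I,\mu}&=\bigwedge_{v:\,\mu\in W_v}\ \bigwedge_{\sigma\in v}\bar\pi_\sigma, &
\bar q_{I,\nu}&=\bigwedge_v\Big(d_{v^\nu}\vee\bigvee_{\mu\in W_v}\bar e_{I,\mu}\Big).
\end{align*}
For $\sigma\in v$ put
\begin{equation}\label{gatelatch}
\hat\alpha_\sigma=\pi_\sigma\wedge F_v(q_{I,1},q_{I,2},q_{I,3}),\qquad
\hat\beta_\sigma=\bar\pi_\sigma\vee F_v(\bar q_{I,1},\bar q_{I,2},\bar q_{I,3}).
\end{equation}
In words, a pulse at $\sigma$ broadcasts the address of $v$, and the three inputs of $v$ answer.

\medskip
\noindent(iii) {\it Outputs.}
Every site of block $I$ that is not needed for anything else is a gate computing $d_{(I,1)}$. Such a gate is called an {\it output}.

\begin{lem}\label{layout}
These specifications can be met by a network $\Phi_k(\cN')$ of width $k$ with the following properties.
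\begin{itemize}
\item[\rm(a)] The first $k-\lfloor\sqrt k\rfloor$ sites of each cell are outputs.
\item[\rm(b)] The gates that are not latches form an acyclic circuit, in which every path has at most $k^{22}-2$ gates. Each such gate $g$ therefore computes an increasing function $\hat g$ of the terminals.
\item[\rm(c)] Every path of this circuit that ends at an output or at a gate $\alpha$ or $\beta$ of block $I$ stays in the blocks $I-1,I,I+1$. The gate $\alpha_\sigma$ is the conjunction of $\pi_\sigma$ and one other site, and $\beta_\sigma$ is the disjunction of $\bar\pi_\sigma$ and one other site.
\item[\rm(d)] The map $\Phi_k$ is continuous, and it turns translation by one cell into translation by $Q$ cells.
\end{itemize}
\end{lem}

\begin{proof}
Consider a disjunction or conjunction of sites, at most one from each cell of an interval. It can be made available in every cell of the interval by two gates per cell: one chain accumulates it from left to right, and a second chain copies the result back. We call this a {\it wire}.

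Use wires along the blocks $I-1,I,I+1$ for the $4\ell+6$ quantities $e_{I,\mu}$, $\bar e_{I,\mu}$, $q_{I,\nu}$, $\bar q_{I,\nu}$. For a gate $v$, compute $d_v$ by one wire along each group and one along the segment. For a source $v$, use three wires along the segment, for $d_v$ and for \eqref{sourcelatch}. One more wire along block $I$ carries $d_{(I,1)}$, and the outputs copy it.

For a given site $u$ of $\cN'$ there are at most $9(k+1)$ pairs $(v,\nu)$ with $v^\nu=u$. Give each pair its own cell in the segment of $u$. In that cell compute the corresponding terms of $q$ and $\bar q$, with $2\ell$ binary gates. Finally, in each station of a gate $v$, two gates evaluate the two occurrences of $F_v$ in \eqref{gatelatch}.

Apart from outputs, a cell now contains at most
\[
6(4\ell+6)+6+2+2\ell+7=26\ell+51\le\lfloor\sqrt k\rfloor
\]
sites. This gives (a). Every path has at most $12Q+\ell+2\le k^{22}-2$ gates, which gives (b), and (c) holds by construction. All choices can be made by a fixed prescription in terms of relative positions. Then block $I$ depends only on the cells $I-1,I,I+1$ of $\cN'$, and (d) follows.
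\end{proof}

We write $F_v(d)$ for $F_v(d_{v^1},d_{v^2},d_{v^3})$.

\begin{lem}\label{bus}
Let $v$ be a gate in cell $I$ of $\cN'$ and let $\sigma\in v$. For any values of the terminals:
\begin{itemize}
\item[\rm(a)] if $\pi_\sigma=1$, then $\hat\alpha_\sigma\ge F_v(d)$;
\item[\rm(b)] if at most one $0$-source of block $I$ equals $0$, then $\hat\beta_\sigma\ge F_v(d)$.
\end{itemize}
\end{lem}

\begin{proof}
If $\pi_\sigma=1$, then $e_{I,\mu}=1$ for all $\mu\in W_v$. Hence $q_{I,\nu}\ge d_{v^\nu}$, and (a) follows.

In (b) we may assume $\bar\pi_\sigma=0$. Then all other $0$-sources of the block equal $1$, so $\bar e_{I,\mu}=1$ for $\mu\notin W_v$. Every address other than $W_v$ contains such a $\mu$. Hence all terms of $\bar q_{I,\nu}$ other than the term of $v$ equal $1$, and $\bar q_{I,\nu}\ge d_{v^\nu}$.
\end{proof}

\section{General result for towers of networks}

Let $n>k_0$, let $\cN_n$ be any network of width $n$, and put $\cN_k=\Phi_k(\cN_{k+1})$ for $k_0\le k<n$. Each cell of $\cN_k$ {\it covers} an interval of $Q_{k_0}\cdots Q_{k-1}$ cells of $\cN_{k_0}$.

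Our probability space carries independent Poisson processes on the time axis $\R$, possibly with independent labels. Each process is attached to one cell of $\cN_{k_0}$, and they include the marks of Subsection \ref{sec:net}. A {\it signal} is a right-continuous function $\R\to\{0,1\}$ with finitely many jumps in bounded intervals. Fix $b\in\{0,1\}$ and a finite interval $\Lambda$ of cells of $\cN_{k_0}$. Put
\[
\varepsilon_0=\frac{p_{k_0}^{2k_0^2}}{3k_0T_{k_0}} .
\]
We consider random signals $x_v$, indexed by the sites of $\cN_{k_0}$, under two conditions.

\begin{cond}\label{errors}
{\bf(Rare errors)} Each site $v$ has a random set of {\it error times}. The expected number of these in $(s,t]$ is at most $\varepsilon_0(t-s)$. The error times in $(s,t]$ are determined by the Poisson points in $(s-1,t]$ attached to the cell of $v$.
\end{cond}

\begin{cond}\label{dynamics}
{\bf(Dynamics)} We have $x_v(t)=b$ if $t\le0$ or if $v$ is outside $\Lambda$. In $\Lambda$ and at positive times, $x_v$ changes only at its marks and its error times. At a mark that is not an error time, it is updated as in Subsection \ref{sec:net}.
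\end{cond}

\begin{thm}\label{general}
Assume Conditions \ref{errors} and \ref{dynamics}. Let $z$ be an output of $\cN_{k_0}$ and let $t\ge0$. Then $\P(x_z(t)\ne b)\le1/k_0$ in each of the following cases:
\begin{itemize}
\item[\rm(a)] $\Lambda$ is covered by two cells of $\cN_{n-1}$;
\item[\rm(b)] every site of $\cN_n$ is a gate that copies itself, and $t\le1/p_n$.
\end{itemize}
\end{thm}

It is enough to treat $b=1$. Indeed, exchange $0$ with $1$ and replace every function $F$ by its dual $1-F(1-\cdot)$. This exchanges $\pi,e,q,\alpha$ with $\bar\pi,\bar e,\bar q,\beta$ and preserves the majority function. The construction is preserved except for the formula for $d_v$ at a gate. Of that formula we shall use only its monotonicity and \eqref{decode}, and both are symmetric. So we assume $b=1$ until the proof of Theorem \ref{general} is complete. All estimates of signals will be lower bounds.

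\subsection{Estimates along the tower}

We define signals $x^k_v$ for the sites of $\cN_k$ recursively. Let $x^{k_0}=x$, and put
\begin{equation}\label{lift}
x^{k+1}_v(t)=d_v\big(\underline x^k(t)\big),\qquad\text{where}\quad
\underline x^k_u(t)=\min_{t-T_k\le s\le t}x^k_u(s).
\end{equation}
These are again signals, and they equal $1$ for $t\le0$.

The interval $S^k_j=((j-1)T_k,jT_k]$ is called {\it slot} $j$ of level $k$. Let $\cF_k(i,j)$ be generated by the Poisson points in $S^k_{j-1}\cup S^k_j$ that are attached to cells covered by the cells $i-2,\dots,i+2$ of $\cN_k$. A family of these $\sigma$-fields is independent if the cells $i$ are at mutual distance at least $5$, or if the slots $j$ are at mutual distance at least $2$. In particular, events belonging to different stations are independent, whatever slots they involve.

We say that level $k$ is {\it reliable} if there are events $A(i,j)$, $B(v,j)$ and $C(v,j)$ in $\cF_k(i,j)$, where $v$ lies in cell $i$, with the following properties.
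\begin{itemize}
\item[(R1)] $\P(A(i,j))\le p_k^{2k^2}$. Outside $A(i,j)$, for every gate $v$ of cell $i$ and every $t\in S^k_j$,
\[
F_v(x^k(s))=1\ \text{ for all }s\in[t-\tau_k,t)\quad\Longrightarrow\quad x^k_v(t)=1 .
\]
\item[(R2)] For a $0$-source $v$, $\P(B(v,j))\le p_k^{1-\gamma_k}$. Outside $B(v,j)$ we have $x^k_v=1$ on $S^k_j$.
\item[(R3)] For a $1$-source $v$, $\P(C(v,j))\ge p_k^{1+\gamma_k}$. On $C(v,j)$ we have $x^k_v=1$ on $[jT_k-\theta_k,jT_k]$.
\end{itemize}
We shall prove by induction that all levels are reliable.

\subsubsection{The bottom level}

\begin{lem}\label{base}
Level $k_0$ is reliable.
\end{lem}

\begin{proof}
Write $k=k_0$ and omit this index from the scales. Let $E$ be the event that some site of cell $i$ has an error time in $((j-3/2)T,jT]$. By Condition \ref{errors}, $E\in\cF_k(i,j)$ and $\P(E)\le p^{2k^2}/2$.

Cut $((j-1)T-\tau,jT]$ into intervals of length $\tau/2$. Let $A(i,j)$ be the union of $E$ and the event that some gate of cell $i$ has no mark in one of these intervals. Then
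\[
\P(A(i,j))\le k(2k^{26}+2)e^{-1/(2p)}+p^{2k^2}/2\le p^{2k^2}.
\]
Outside $A(i,j)$, a gate $v$ has a mark in $(t-\tau,t]$ for every $t\in S_j$. Under the hypothesis in (R1), the last such mark sets $v$ to $1$.

For a $0$-source $v$, let $B(v,j)$ be the event that $E$ occurs, or $v$ has a mark setting it to $0$ in $((j-3/2)T,jT]$, or $v$ has no mark setting it to $1$ in $((j-3/2)T,(j-1)T]$. Since $T=k^4\theta$,
\[
\P(B(v,j))\le p^{2k^2}+\tfrac32k^4p+e^{-k^4/2}\le p^{19/20}.
\]

For a $1$-source $v$, let $C(v,j)$ be the event that $E$ fails, $v$ has a mark setting it to $1$ in $(jT-2\theta,jT-\theta]$, and $v$ has no mark setting it to $0$ in $(jT-2\theta,jT]$. Then
\[
\P(C(v,j))\ge(1-e^{-p})e^{-2}-p^{2k^2}\ge p^{21/20}.
\]

In each of the three cases, a mark sets the site to $1$ and nothing sets it back during the relevant time. If this mark is at a nonpositive time or outside $\Lambda$, it does not act, but then the site already equals $1$. This proves (R1)--(R3).
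\end{proof}

\subsubsection{Wires and latches}

Suppose that level $k<n$ is reliable. We omit the index $k$ and mark the objects of level $k+1$ with a prime. Fix a cell $I$ of $\cN'$.

Slot $l$ is called {\it faulty} if $A(i,l-1)\cup A(i,l)$ occurs for some cell $i$ in the blocks $I-1,I,I+1$. A $0$-source $u$ is {\it active} at $l$ if $B(u,l-1)\cup B(u,l)$ occurs. These events involve only Poisson points in $((l-3)T,lT]$, attached to cells covered by the cells $I-2,\dots,I+2$ of $\cN'$. Moreover,
\begin{equation}\label{faulty}
\P(l\text{ is faulty})\le6Qp^{2m}\le p^{2m-1},\qquad
\P(u\text{ is active at }l)\le2p^{1-\gamma}.
\end{equation}

For a time $t$ and a terminal $u$, put
\[
\xi^t_u=\min\{x_u(s):\ t-\theta+2\tau\le s<t\}.
\]

\begin{lem}\label{wires}
Let $t\in S_l$.
\begin{itemize}
\item[\rm(a)] If $l$ is not faulty and $g$ is an output or a gate $\alpha$ or $\beta$ of block $I$, then $x_g(t)\ge\hat g(\xi^t)$.
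\item[\rm(b)] For every site $v$ of $\cN'$ we have $d_v(\xi^t)\ge x'_v(t)$.
\item[\rm(c)] We have $\xi^t_u=1$ if $u$ is a $0$-source that is not active at $l$. The same holds if $u$ is a $1$-source, $C(u,l)$ occurs and $t\ge lT-2\tau$.
\end{itemize}
\end{lem}

\begin{proof}
Put $t_0=t-\theta+2\tau$. Then $[t_0,t]\subset S_{l-1}\cup S_l$. If $l$ is not faulty, Lemma \ref{layout}(c) shows that the implication in (R1) holds on $[t_0,t]$ for every gate $f$ on a path to $g$.

Let the depth of $f$ be the largest number of gates on a path ending at $f$. We claim that if $f$ has depth $D$ and $\hat f(\xi^t)=1$, then $x_f=1$ on $[t_0+D\tau,t]$. By induction on $D$, each input of $f$ is at least its value under $\xi^t$ throughout $[t_0+(D-1)\tau,t)$. So $F_f=1$ there, and (R1) gives the claim. Since $D\le k^{22}-2$, we have $t_0+D\tau\le t$, and (a) follows.

Part (b) holds because $\xi^t\ge\underline x(t)$. Part (c) follows from (R2) and (R3).
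\end{proof}

\begin{lem}\label{latch}
Let $\lambda$ be a latch in cell $i$, with gates $\alpha,\beta$. Let $t\in S_j$ and $l<j$. Suppose that none of $A(i,l),\dots,A(i,j)$ occurs, that $x_\alpha=1$ on $[lT-2\tau,lT)$, and that $x_\beta=1$ on $[lT-2\tau,t)$. Then $x_\lambda=1$ on $[lT-\tau,t]$.
\end{lem}

\begin{proof}
By (R1), $x_\lambda=1$ on $[lT-\tau,lT]$. If $x_\lambda$ vanishes somewhere in $(lT,t]$, then by right-continuity there is a first such time $s$. On $[s-\tau,s)$ we have $x_\lambda=x_\beta=1$, so $F_\lambda=1$. This contradicts (R1).
\end{proof}

\subsubsection{The simulated gates}

\begin{lem}\label{gates}
Level $k+1$ satisfies {\rm(R1)}.
\end{lem}

\begin{proof}
Call slot $l$ {\it bad} if it is faulty, or if two different $0$-sources of block $I$ are active at $l$. Call a station $\sigma$ {\it exposed} at $l$ if $\bar\pi_\sigma$ is active at $l$ or $A(\sigma,l-1)\cup A(\sigma,l)$ occurs. Put $U=p^{-3/2}$, so that $\tau'=UT$, and let $\mathcal W_j=\{j-U+1,\dots,j\}$. Let $E(j)$ be the union of three events:
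\begin{itemize}
\item[$E_1$:] at least $a$ slots in $\mathcal W_j$ are bad;
\item[$E_2$:] at some $l\in\mathcal W_j$, at least $a$ stations of block $I$ are exposed;
\item[$E_3$:] for some station $\sigma$ of block $I$, the event $C(\pi_\sigma,l)$ occurs for fewer than $a$ values $l\in\mathcal W_j$ with $l\le j-2$.
\end{itemize}

\smallskip
{\it Step 1: the probability of $E(j)$.}
By \eqref{faulty} and the independence of different stations, a given slot is bad with probability at most $p^{2m-1}+4Q^2p^{1.8}\le p^{1.7}$. Slots that are congruent modulo $3$ are bad independently, and on $E_1$ some residue class contains at least $a/3$ bad slots. Hence
\[
\P(E_1)\le3(Up^{1.7})^{a/3}=3p^{a/15}.
\]
The stations are exposed at $l$ independently, each with probability at most $4p^{0.9}$. Hence
\[
\P(E_2)\le U(4Qp^{0.9})^a\le p^{a/15}.
\]
For $E_3$, divide the even values of $l$ in question into $a$ sets of at least $U/(3a)$ elements. On $E_3$, one of these sets contains no success for some station. The events $C(\pi_\sigma,l)$ with $l$ even are independent and have probability at least $p^{1.1}$. Hence
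\[
\P(E_3)\le Qa\exp\big(-p^{-0.4}/(3a)\big)\le p^{a/15}.
\]

Let $A'(I,J)$ be the union of the events $E(j)$ with $S_j\subset S'_J$. It belongs to $\cF_{k+1}(I,J)$, because $(U+2)T\le T'$. Since $a=k^5$,
\[
\P(A'(I,J))\le5p^{a/15-4}\le p^{2k^2(k+1)^2}=(p')^{2(k+1)^2}.
\]

\smallskip
{\it Step 2: the implication in {\rm(R1)}.}
Suppose that $E(j)$ fails. Let $t\in S_j$, and let $v$ be a gate of cell $I$ with $F_v(x'(s))=1$ for all $s\in[t-\tau',t)$. This interval contains every $s<t$ that lies in a slot of $\mathcal W_j$. By Lemma \ref{wires}(b),
\begin{equation}\label{target}
F_v\big(d(\xi^s)\big)=1\qquad\text{for all such }s .
\end{equation}

Call a station $\sigma\in v$ {\it safe} if it is not exposed at any bad slot of $\mathcal W_j$. As $E_1$ and $E_2$ fail, fewer than $a^2$ stations are unsafe. By \eqref{decode} and \eqref{lift}, it is enough to prove that the latch of each safe station $\sigma$ equals $1$ on $[t-T,t]$. We check the three hypotheses of Lemma \ref{latch}.

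First, $A(\sigma,l)$ fails for every $l\in\mathcal W_j$. Otherwise $l$ would be bad and $\sigma$ would be exposed at $l$.

Second, let $s<t$ lie in $S_l$ with $l\in\mathcal W_j$. If $\sigma$ is not exposed at $l$, then $x_{\bar\pi_\sigma}=1$ on $[s-\tau,s)$. Lemma \ref{layout}(c) and (R1) then give $x_{\beta_\sigma}(s)=1$. If $\sigma$ is exposed at $l$, then $l$ is not bad. In that case Lemma \ref{wires}(c) shows that at most one $0$-source of block $I$ has value $0$ in $\xi^s$. By Lemma \ref{wires}(a), Lemma \ref{bus}(b) and \eqref{target}, we again have $x_{\beta_\sigma}(s)=1$.

Third, since $E_1$ and $E_3$ fail, there is a slot $l\in\mathcal W_j$ with $l\le j-2$ which is not bad and for which $C(\pi_\sigma,l)$ occurs. By Lemma \ref{wires}(a),(c), Lemma \ref{bus}(a) and \eqref{target}, $x_{\alpha_\sigma}=1$ on $[lT-2\tau,lT)$.

Lemma \ref{latch} now gives $x_{\lambda_\sigma}=1$ on $[lT-\tau,t]$. This interval contains $[t-T,t]$, and so $x'_v(t)=1$.
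\end{proof}

\subsubsection{The simulated sources}

\begin{lem}\label{sources}
Level $k+1$ satisfies {\rm(R2)} and {\rm(R3)}.
\end{lem}

\begin{proof}
Let $v$ be a source in cell $I$, with latch $\lambda$. Say that $v$ is {\it set} at $l$ if $C(u,l)$ occurs for all sources $u$ appearing in $\hat\alpha$. Say that $v$ is {\it threatened} at $l$ if all sources appearing in $\hat\beta$ are active at $l$. Events of the first kind are independent of events of the second kind, because $\Sigma$ and $\Sigma'$ are disjoint.

Let $l<j$. Suppose that $v$ is set at $l$, that none of the slots $l,\dots,j$ is faulty, and that $v$ is threatened at none of them. By Lemma \ref{wires}, $x_\alpha=1$ on $[lT-2\tau,lT)$ and $x_\beta=1$ on $S_l\cup\dots\cup S_j$. Lemma \ref{latch} and \eqref{lift} then give
\begin{equation}\label{pulse}
x'_v=1\quad\text{on }[(l+1)T,jT].
\end{equation}
Put $M=p^{-4}$ and $j=JM$, so that $jT=JT'$.

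Suppose first that $v$ is a $1$-source. Let $C'(v,J)$ be the event just described, with $l=j-p^{-2}$. It belongs to $\cF_{k+1}(I,J)$. Since $\theta'=(k+1)^{22}p^{-3/2}T\le(p^{-2}-1)T$, \eqref{pulse} gives the conclusion required in (R3). By \eqref{faulty},
\begin{align*}
\P(C'(v,J))&\ge p^{m(1+\gamma)}\big(1-2p^{-2}(2p^{0.9})^3\big)-2p^{-2}p^{2m-1}\\
&\ge p^{m(1+\gamma)+5}=(p')^{1+\gamma'}.
\end{align*}

Suppose next that $v$ is a $0$-source. Let $B'(v,J)$ be the union of the following events:
\begin{itemize}
\item $v$ is set at no $l$ with $j-2M+3\le l\le j-M-1$;
\item $v$ is threatened at some $l$ with $j-2M+3\le l\le j$;
\item some $l$ with $j-2M+3\le l\le j$ is faulty.
\end{itemize}
It belongs to $\cF_{k+1}(I,J)$. Outside it, \eqref{pulse} gives $x'_v=1$ on $S'_J$. Here $v$ is set at a given slot with probability at least $p^{3.3}$, independently for the even slots. Therefore
\begin{align*}
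\P(B'(v,J))&\le\exp(-p^{3.3}M/3)+2M(2p^{1-\gamma})^m+2Mp^{2m-1}\\
&\le p^{m(1-\gamma)-5}=(p')^{1-\gamma'}.\qedhere
\end{align*}
\end{proof}

\subsection{Proofs of Theorems \ref{general}, \ref{main} and \ref{second}}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemmas \ref{base}, \ref{gates} and \ref{sources}, the levels $k_0,\dots,n$ are reliable. Put $z_{k_0}=z$. For $k>k_0$, let $z_k$ be the first site of the cell of $\cN_k$ that covers the cell of $z$. For $k<n$, the site $z_k$ is an output and $\hat z_k=d_{z_{k+1}}$. By Lemma \ref{wires}(a),(b),
\[
x^k_{z_k}(t)\ge x^{k+1}_{z_{k+1}}(t)
\]
unless the slot of level $k$ that contains $t$ is faulty for the block of $z_k$. By \eqref{faulty},
\begin{equation}\label{chain}
\P(x_z(t)=0)\le\sum_{k=k_0}^{n-1}p_k+\P\big(x^n_{z_n}(t)=0\big).
\end{equation}

Consider case (a). By \eqref{lift} and induction, all signals in a cell that covers no part of $\Lambda$ are identically $1$. Hence at most two latches in the segment of the gate $z_n$ ever differ from $1$. By \eqref{decode}, the last term in \eqref{chain} vanishes.

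In case (b), let $s>0$ be the first time at which $x^n_{z_n}$ vanishes. Since $z_n$ copies itself, the implication in (R1) fails at $s$. At most $t+1$ slots of level $n$ meet $(0,t]$. So the last term in \eqref{chain} is at most $(t+1)p_n^{2n^2}\le p_n$.

In both cases the right side of \eqref{chain} is at most $\sum_{k\ge k_0}p_k\le1/k_0$.
\end{proof}

We use two standard facts about finite range spin systems with bounded rates; see \cite[Chapter I]{Lig}. If the spins outside a finite interval are frozen, the resulting process converges in law to the infinite system as the interval increases to $\Z$. Also, every limit point of the time averages of the law of the process is an invariant measure.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $k_0\ge\delta^{-2}$ large enough for the preceding results, and put $\varepsilon=\varepsilon_0/3$. Let $\cR$ consist of the rules $c^0+2\varepsilon$, one for each type of site in a network of width $k_0$. These rules are attractive and strictly positive.

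Let $\X_n\subset\cR^\Z$ be the set of all translates of the rule sequences of the networks $\Phi_{k_0}\circ\dots\circ\Phi_{n-1}(\cN_n)$, where $\cN_n$ is any network of width $n$. By Lemma \ref{layout}(d), finitely many translations suffice, and $\X_n$ is compact. The sets $\X_n$ are nonempty, shift invariant and decreasing. Hence $\X=\bigcap_n\X_n$ is nonempty, closed and shift invariant.

Let $\omega\in\X$. For every $n$, some translate of $\omega$ comes from a tower with top level $n$. For infinitely many $n$ the translation has the same residue modulo $k_0$. These towers induce the same partition of $\Z$ into cells. Let $Z$ consist of the first $k_0-\lfloor\sqrt{k_0}\rfloor$ sites of each cell. It has density at least $1-\delta$, and its sites are outputs in each of these towers.

If $|c-c^\omega|\le\varepsilon$, then $0\le c-c^0\le\varepsilon_0$. So the system with rates $c$ can be built from the marks of Subsection \ref{sec:net} and independent Poisson error times of rate $\varepsilon_0$. At an error time the spin flips with probability $(c-c^0)/\varepsilon_0$. Start with all spins equal to $b$, and freeze those outside a finite interval $\Lambda$ of cells. Conditions \ref{errors} and \ref{dynamics} hold, and for large $n$ we are in case (a) of Theorem \ref{general}. Letting $\Lambda$ increase to $\Z$ gives \eqref{memory}. Since $\delta<1/2$, the time averages for $b=0$ and $b=1$ lead to different invariant measures.
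\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
(i) Fix $\omega\in\X$. Passing to a subsequence of the towers above, by a diagonal argument, we may assume that they eventually assign the same type to each site. Number the types $1,\dots,J$ and put $N=2J+1$.

Define a translation invariant system as follows. Every site $y$ carries independent marks of all $J$ types. At a mark of type $j$, compute the value $w$ that a site of type $j$ would take, with the relative positions of the inputs multiplied by $N$. Set the spin at $y$ to $1$ if $w=1$ and $\eta(y+j)=1$. Set it to $0$ if $w=0$ and $\eta(y+J+j)=0$. Otherwise leave it unchanged. In addition, flip each spin at noise marks of rate $\varepsilon_0/2$. This system is attractive, has finite range and has positive rates. Let $R$ be the total rate of all these marks at one site.

If site $x$ has type $j$, put $h_{Nx}=0$ and, for $1\le j'\le J$,
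\[
h_{Nx+j'}=-h_{Nx+J+j'}=\begin{cases}H,&j'=j,\\-H,&j'\ne j.\end{cases}
\]
Represent the field by marks of rate $H$ that align the spin with it. While the $2J$ spins following $Nx$ are aligned, the site $Nx$ obeys the marks of type $j$ and ignores those of the other types.

Declare $t$ to be an error time for $x$ in two situations. The first is a noise mark at $Nx$. The second is any other mark at $Nx$ such that, at one of the $2J$ following sites, the last mark in $(t-1,t)$ is missing or is not a field mark. The expected number of error times per unit time is at most
\[
\varepsilon_0/2+2JR\,(R/H+e^{-H}),
\]
which is at most $\varepsilon_0$ for large $H$. Attach all marks at $Nx,\dots,Nx+2J$ to the cell of $x$. Start with the value $b$ on $N\Z$ and with all other spins aligned, and freeze the system outside the sites that correspond to $\Lambda$. Then the spins on $N\Z$ satisfy Conditions \ref{errors} and \ref{dynamics}. We conclude as in the proof of Theorem \ref{main}.

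(ii) Let every site of $\cN_n$ be a gate that copies itself. By Lemma \ref{layout}(d), the rule sequence of $\cN_{k_0}$ has period $L=k_0\prod_{k=k_0}^{n-1}Q_k$. Since $Q_k\le k^{22}$, \eqref{scales} gives
\[
L^{1/11}\le k_0\prod_{k=k_0}^{n-1}k^2\le\log(1/p_n).
\]
The assertion follows from case (b) of Theorem \ref{general}, on letting $\Lambda$ increase to $\Z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abr} N. Abramson, The ALOHA system: another alternative for computer communications, {\it AFIPS Conference Proceedings} {\bf 37} (1970), 281--285.

\bibitem{Ga86} P. G\'acs, Reliable computation with cellular automata, {\it J. Comput. System Sci.} {\bf 32} (1986), 15--78.

\bibitem{Ga01} P. G\'acs, Reliable cellular automata with self-organization, {\it J. Stat. Phys.} {\bf 103} (2001), 45--267.

\bibitem{GT} P. G\'acs and I. T\"orm\"a, Stable multi-level monotonic eroders, {\it Theory Comput. Syst.} {\bf 66} (2022), 322--353.

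\bibitem{Gr82} L. F. Gray, The positive rates problem for attractive nearest neighbor spin systems on $\Z$, {\it Z. Wahrsch. Verw. Gebiete} {\bf 61} (1982), 389--404.

\bibitem{Gr01} L. F. Gray, A reader's guide to Gacs's ``positive rates'' paper, {\it J. Stat. Phys.} {\bf 103} (2001), 1--44.

\bibitem{Har} T. E. Harris, A correlation inequality for Markov processes in partially ordered state spaces, {\it Ann. Probab.} {\bf 5} (1977), 451--454.

\bibitem{KS} W. H. Kautz and R. C. Singleton, Nonrandom binary superimposed codes, {\it IEEE Trans. Inform. Theory} {\bf 10} (1964), 363--377.

\bibitem{Kur} G. L. Kurdyumov, An example of a nonergodic one-dimensional homogeneous random medium with positive transition probabilities, {\it Soviet Math. Dokl.} {\bf 19} (1978), 211--214.

\bibitem{Lig} T. M. Liggett, {\it Interacting Particle Systems}, Springer, New York, 1985.

\bibitem{MST} I. Marcovici, M. Sablik and S. Taati, Ergodicity of some classes of cellular automata subject to noise, {\it Electron. J. Probab.} {\bf 24} (2019), paper no. 41.

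\bibitem{MB} D. E. Muller and W. S. Bartky, A theory of asynchronous circuits, in {\it Proceedings of an International Symposium on the Theory of Switching}, Harvard University Press, 1959, 204--243.

\bibitem{vN} J. von Neumann, Probabilistic logics and the synthesis of reliable organisms from unreliable components, in {\it Automata Studies}, Princeton University Press, 1956, 43--98.

\bibitem{Toom} A. L. Toom, Stable and attractive trajectories in multicomponent systems, in {\it Multicomponent Random Systems}, Dekker, New York, 1980, 549--575.

\bibitem{Tsi} B. S. Tsirelson (Cirel'son), Reliable storage of information in a system of unreliable components with local interactions, in {\it Locally Interacting Systems and Their Application in Biology}, Lecture Notes in Math. {\bf 653}, Springer, 1978, 15--30.

\end{thebibliography}

\end{document}
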